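\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\bfG}{\mathbf G}
\newcommand{\calO}{\mathcal O}
\newcommand{\calV}{\mathcal V}
\newcommand{\bbF}{\mathbb F}
\newcommand{\SL}{\operatorname{SL}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Commensurated subgroups in positive characteristic]{A commensurated subgroup theorem for lattices in products in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Margulis--Zimmer conjecture for non-uniform irreducible lattices in products of at least two higher rank simple groups over local fields of positive characteristic. When infinitely many places are inverted, we also cover anisotropic groups.
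\end{abstract}

\section{Introduction and statement of the main result}

\subsection{Motivation}
A subgroup $\Lambda<\Gamma$ is \emph{commensurated} if it is commensurable with each of its conjugates. Margulis and Zimmer conjectured that the infinite commensurated subgroups of a higher rank $S$-arithmetic group arise only by shrinking $S$. See~\cite{SW} and~\cite{FML} for the formulation over global fields. The purpose of this paper is to prove this for lattices in products over function fields, assuming that the global group is isotropic and that the local factors have property~(T).

The basic example is
\[
\SL_3(\bbF_q[t,t^{-1}])<\SL_3\bigl(\bbF_q((t))\bigr)\times\SL_3\bigl(\bbF_q((t^{-1}))\bigr).
\]
It commensurates $\SL_3(\bbF_q[t])$ and $\SL_3(\bbF_q[t^{-1}])$. The conjecture predicts that, up to commensurability, there are no other infinite commensurated subgroups of infinite index.

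A harder example is the quasi-split group $\mathrm{SU}_3$ of the extension $\bbF_{q^2}(t)/\bbF_q(t)$, with two places of even degree inverted. This is again a lattice in a product of two copies of $\SL_3$, but its global rank is one. In characteristic zero such groups are treated by showing that a distorted unipotent element normalises a subgroup commensurable with $\Lambda$. Here unipotent elements have finite order, so that statement carries no information.

\subsection{Notation and basic setup}
Let $K$ be a global function field with set of places $\calV$. Let $\bfG<\mathbf{SL}_n$ be a connected, simply connected, absolutely almost simple $K$-group. We put $G_v=\bfG(K_v)$ and $C_v=\bfG(\calO_v)$. For $S\subset\calV$ we write $G_S$ for the restricted product of the $G_v$, $v\in S$, and $\calO[S]$ for the ring of $S$-integers. A subgroup of $\bfG(K)$ is \emph{$S$-arithmetic} if it is commensurable with $\bfG(\calO[S])$. It is \emph{bounded at $v$} if it is relatively compact in $G_v$. We abbreviate totally disconnected locally compact to \emph{tdlc}, and we set $[x,y]=xyx^{-1}y^{-1}$.

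\subsection{Main result}

\begin{theorem}\label{T:main}
Let $S\subset\calV$ and let $\Gamma<\bfG(K)$ be $S$-arithmetic. Assume that
\begin{enumerate}
\item $\bfG$ is $K$-isotropic,
\item $S$ has at least two elements,
\item $\bfG$ has $K_v$-rank at least two for every $v\in S$.
\end{enumerate}
Then every infinite commensurated subgroup of $\Gamma$ is $S'$-arithmetic for some non-empty $S'\subset S$.
\end{theorem}

Conditions (1) and (3) hold whenever $\bfG$ has $K$-rank at least two. There is no restriction on the characteristic or on the type. The proof passes through the next result, in which $\bfG$ may be anisotropic.

\begin{theorem}\label{T:nondiscrete}
Let $\Gamma<\bfG(K)$ be $S$-arithmetic, where $\bfG$ has $K_v$-rank at least two for every $v\in S$. Let $\Lambda<\Gamma$ be infinite and commensurated. If $S$ is infinite, or if $\Lambda$ is not discrete in $G_w$ for some $w\in S$, then $\Lambda$ is $S'$-arithmetic for some non-empty $S'\subset S$.
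\end{theorem}

\begin{remark}
In characteristic zero, cases of the conjecture were proved by Venkataramana~\cite{Ve}, by Shalom and Willis~\cite{SW}, and by Shalom, Venkataramana and Willis~\cite{SVW}. To our knowledge, the only case in the literature in positive characteristic is~\cite[Theorem~6]{SVW}, where $\bfG$ is split of rank at least two and $|S|=1$. Fisher, Mj and van Limbeek~\cite{FML} treat, also in positive characteristic, normal subgroups of lattices that have a dense commensurator.

Our theorems do not settle the whole conjecture over function fields. They do not apply if $|S|=1$ or if $S$ contains a place of rank one. For anisotropic $\bfG$ and finite $S$, they leave open the case where $\Lambda$ is discrete in every factor.
\end{remark}

\subsection{Strategy of proof}
The framework is that of Bader, Furman and Sauer~\cite{BFS}. A commensurability class is encoded by a dense representation in a tdlc group $L$. This is compared with a local factor by taking a closure in the product, and the class is finally identified from the places where it is unbounded. In~\cite{BFS} the arithmetic structure comes from the fact that $\Lambda$ is a lattice. We do not know this in advance, and argue as follows.

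\begin{enumerate}
\item To $a\in G_w$ we attach a \emph{drift} $\delta(a)$, the rate at which the flow of $a$ on $\Gamma\backslash G_S$ distorts compact open subgroups of $L$. We show that it is the mean modulus of an equivariant family of closed subgroups of $L$. This is a cocycle version of a theorem of Baumgartner and Willis~\cite{BW} on a single automorphism. It plays the role that the multiplicative ergodic theorem has in Margulis' proof of superrigidity.
\item For $\SL_2$ we compare the drifts at two places where $\Lambda$ is unbounded. Temperedness of the automorphic spectrum gives equidistribution at the optimal rate, as for Ramanujan graphs~\cite{LPS}. It follows that each normalised drift is at most $1-\epsilon$ times the other, so both vanish. We deduce that $\Lambda$ has a non-discrete projection.
\item A non-discrete projection and property~(T) force $\Lambda$ to be arithmetic. This is Theorem~\ref{T:nondiscrete}.
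\item For isotropic $\bfG$, a commutator with a root element shows that $\Lambda$ has infinite intersection with a copy of $\SL_2$ over a finite extension of $K$. Steps (2) and (3) then give Theorem~\ref{T:main}.
\end{enumerate}

\section{Generalities on commensurated subgroups}

We use the following standard facts, for which we refer to~\cite{Ma} and~\cite{Pr}. Suppose that $\bfG$ is $K_v$-isotropic. Then proper normal subgroups of $G_v$ are central, proper open subgroups are compact, and $G_v$ has the Howe--Moore property. If the $K_v$-rank is at least two, $G_v$ has property~(T). By strong approximation, $\bfG(K)$ is dense in $G_{\calV-\{v\}}$. An infinite $S$-arithmetic group $\Gamma$ is Zariski dense, and it is a lattice in $G_S$. If $S$ is finite and the sum of the local ranks is at least two, then $\Gamma$ is finitely generated and its non-central normal subgroups have finite index. In particular its abelianisation is finite.

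As in~\cite{BFS}, a \emph{dense tdlc representation} of $(\Gamma,\Lambda)$ is a homomorphism $\phi\colon\Gamma\to L$ with dense image in a tdlc group, such that $\phi^{-1}(U)$ is commensurable with $\Lambda$ for every compact open subgroup $U<L$. We take $L$ second countable. The closure of $\Gamma$ in $\mathrm{Sym}(\Gamma/\Lambda)$ is an example. Conversely, $\phi^{-1}(U)$ is commensurated for every homomorphism $\phi$ to a tdlc group.

\begin{lemma}\label{L:Zariski}
An infinite subgroup $\Lambda<\bfG(K)$ that is commensurated by a Zariski dense subgroup is Zariski dense and contains an element of infinite order.
\end{lemma}

\begin{proof}
The identity component of the Zariski closure is non-trivial and normal, hence equal to $\bfG$. Torsion elements of $\SL_n(K)$ have bounded order, so they are not Zariski dense.
\end{proof}

\begin{lemma}\label{L:Pink}
Let $\bfG$ be $K_w$-isotropic and let $\Lambda<G_w$ be a non-discrete subgroup that is commensurated by a dense subgroup. Then $\overline\Lambda$ is open. Hence it is compact or equal to $G_w$.
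\end{lemma}

\begin{proof}
The group $C=\overline\Lambda\cap C_w$ is infinite, compact and has dense commensurator, so it is Zariski dense. Pink's theorem~\cite[Theorem~0.2]{Pi} attaches to $C$ a closed subfield $k\subset K_w$ of finite index, a simply connected $k$-group $\mathbf H$ and an isogeny $\mathbf H_{K_w}\to\bfG_{K_w}$, such that $\overline{[C,C]}$ is the image of an open subgroup of $\mathbf H(k)$. This model is unique and does not change on passing to an open subgroup of $C$.

The image $D$ of $\mathbf H(k)$ is therefore a closed subgroup normalised by the commensurator of $C$, hence by $G_w$. Thus $D=G_w$, and $C$ is open by the open mapping theorem.
\end{proof}

The next lemma goes back to Venkataramana (see~\cite[Lemma~2.8]{LZ} and~\cite{FML}). We follow the argument of~\cite[Section~3]{BFS}.

\begin{lemma}\label{L:adelic}
Let $\bfG$ be $K_w$-isotropic, and suppose that $\Lambda<\bfG(K)$ contains a $\{w\}$-arithmetic group. Then $\Lambda$ is $S'$-arithmetic, where $S'$ is the set of places at which it is unbounded.
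\end{lemma}

\begin{proof}
By strong approximation the closure $O$ of $\Lambda$ in $G_{\calV-\{w\}}$ is open. For a compact open subgroup $C<O$ we have $\bfG(K)\cap O=\Lambda\cdot(\bfG(K)\cap C)$. The group $\bfG(K)\cap C$ is $\{w\}$-arithmetic, so $\Lambda$ has finite index in $\bfG(K)\cap O$.

Let $v\in S'-\{w\}$. The projection of $O$ to $G_v$ is open and unbounded, hence onto. So $O\cap G_v$ is open and normal in $G_v$, and equals $G_v$. Therefore $O=G_{S'-\{w\}}\times O'$, where $O'<G_{\calV-S'}$ is open with compact projections. For almost all $v$ it contains $C_v$, and $C_v$ is a maximal compact subgroup~\cite[3.9.1]{Ti}. Hence $O'$ is compact.
\end{proof}

\section{Drift and contraction groups}\label{S:drift}

Throughout this section $S$ is finite, $|S|\ge2$, and $\bfG$ is isotropic at all places of $S$. We write $G=G_S$, fix an $S$-arithmetic group $\Gamma$, and give $X=\Gamma\backslash G$ its invariant probability measure. Integrals without a domain are over $X$. We assume that some compactly supported symmetric probability measure on $G$ has norm less than $1$ on $L^2_0(X)$. This holds in both of our applications.

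We fix a homomorphism $\phi\colon\Gamma\to L$ with dense image in a second countable tdlc group, a compact open subgroup $U<L$, and we set $\Lambda=\phi^{-1}(U)$. We write $\gamma\cdot A=\phi(\gamma)A\phi(\gamma)^{-1}$. Since $\Gamma$ has finite abelianisation, $L$ is unimodular.

For a compact subgroup $A$ and an open subgroup $B$ of $L$ put
\[
\rho(A,B)=\log[A:A\cap B].
\]
This is increasing in $A$, and $\rho(A,B\cap B')=\rho(A,B)+\rho(A\cap B,B')$. On compact open subgroups $\rho$ satisfies the triangle inequality, and on conjugates of $U$ it is symmetric. For a closed subgroup $N$ and compact open subgroups $A,B$ put
\[
\beta_N(A,B)=\rho(A\cap N,B)-\rho(B\cap N,A).
\]
This is the logarithm of the ratio of the Haar measures of $A\cap N$ and $B\cap N$ in $N$. Hence
\[
\beta_N(A,B)+\beta_N(B,B')=\beta_N(A,B'),\qquad -\rho(B,A)\le\beta_N(A,B)\le\rho(A,B).
\]

For $g\in G$ let $|g|=\max_v\log\max(\|g_v\|,\|g_v^{-1}\|)$, using the supremum norm on matrices, and let $d(g)=\min_{\gamma\in\Gamma}|\gamma g|$. Let $C(0)=\prod_{v\in S}C_v$, and for $n>0$ let $C(n)$ consist of the $g$ with $\|g_v-1\|\le e^{-n}$ for all $v$.

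\begin{lemma}\label{L:field}
The measure of $\{d>t\}\subset X$ decays exponentially in $t$. There is a strict fundamental domain $\Omega\subset G$ on which $d(\omega)=|\omega|$, and there are constants $c,n_0$, such that the groups $V_g=\gamma\cdot U$, for $g\in\gamma\Omega$, satisfy
\begin{enumerate}
\item $V_{gk}=V_g$ for $k\in C(n_0+2d(g))$,
\item $\rho(V_g,V_{gh})\le c\,(1+d(g)+|h|)$ for all $g,h\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be the measure with spectral gap. Then $\langle\mu^n1_{\{d>t\}},1_{\{d=0\}}\rangle=0$ for $n$ up to a fixed multiple of $t$. This gives the decay.

Choose $n_0$ with $\Gamma\cap C(n_0)=1$. Then $\Gamma\cap gC(n_0+2|g|)g^{-1}=1$ for all $g$. Split each double coset $\Gamma gC(0)$, with $d(g)=t$, into double cosets $\Gamma g'C(n_0+2t)$ with $|g'|=t$. Let $\Omega$ be the union of the cosets $g'C(n_0+2t)$. This proves (1).

If $g\in\gamma\Omega$ and $gh\in\gamma'\Omega$, then $|\gamma^{-1}\gamma'|\le2d(g)+2|h|$. By~\cite{LMR} the word length of $\gamma\in\Gamma$ is $O(1+|\gamma|)$. The triangle inequality now gives (2).
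\end{proof}

The function $\ell(h)=\int\rho(V_g,V_{gh})\,dg$ on $G$ is symmetric, subadditive and locally bounded. We define the \emph{drift} of $a\in G$ by
\[
\delta(a)=\lim_{n\to\infty}\ell(a^n)/n.
\]
A family $N(g)$ of closed subgroups is called \emph{measurable} if $\{g\mid N(g)\cap O\ne\emptyset\}$ is measurable for every compact open set $O\subset L$.

\begin{prop}\label{P:contraction}
Let $a$ lie in a split torus of $G_w$, where $w\in S$. Let $P<G$ be the group of all $p$ for which $(a^{-n}pa^n)_{n\ge0}$ is bounded. There is a measurable family of closed amenable subgroups $N(g)<L$ such that, for each $\gamma\in\Gamma$ and $p\in P$, we have $N(\gamma gp)=\gamma\cdot N(g)$ for almost every $g$, and
\[
\int\beta_{N(g)}(V_{ga},V_g)\,dg=\delta(a).
\]
\end{prop}

Note that $P$ contains $G_v$ for all $v\neq w$.

\begin{proof}
Let $E\subset G$ be finite and non-empty, and put $W_g=\bigcap_{h\in E}V_{gh}$. For fixed $g$ write
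\[
W_n=W_{ga^n},\qquad A_m=\bigcap_{n\ge m}W_n,\qquad M=M_E(g)=\overline{\bigcup_mA_m}.
\]
The group $M$ is amenable, being the closure of an increasing union of compact groups, and $M_E(ga)=M_E(g)$. We first show that
\begin{equation}\label{e:mean}
\int\beta_M(W_1,W_0)=\delta,\qquad\text{where }\delta=\delta(a).
\end{equation}

Put $\ell_n=\int\rho(W_0,W_n)$. The distances between $W_g$ and $V_g$ are integrable, so $\ell_n/n\to\delta$. Also $\ell_n=\int\rho(W_n,W_0)$, because the two integrands differ by the coboundary of the logarithm of the Haar measure of $W_g$. By additivity,
\begin{equation}\label{e:split}
n\int\beta_M(W_1,W_0)=\int\rho(W_n\cap M,W_0)-\int\rho(W_0\cap M,W_n).
\end{equation}
The right hand side is at most $\ell_n$. This gives one inequality in~\eqref{e:mean}. For the other we estimate the two terms separately.

For the second term, note that $\rho(W_0\cap A_m,W_n)$ increases to $\rho(W_0\cap M,W_n)$ as $m\to\infty$. Computing $\rho(W_0,W_n\cap W_m)$ in two ways gives
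\[
\rho(W_0\cap A_m,W_n)\le\rho(W_0\cap W_m,W_n)\le\rho(W_0,W_n)+\rho(W_n,W_m)-\rho(W_0,W_m).
\]
Since $\limsup_m(\ell_m-\ell_{m-n})\ge n\delta$, monotone convergence yields
\begin{equation}\label{e:second}
\int\rho(W_0\cap M,W_n)\le\ell_n-n\delta.
\end{equation}

For the first term, put $T=W_0\cap\dots\cap W_n$, so that $A_n\cap T=A_0$. Comparing the Haar measures of the sets $A_nT\subset A_n(W_0\cap W_n)$ gives
\[
\rho(A_n,W_0)\ge\log[A_n:A_0]-\log[W_n:T]+\rho(W_n,W_0).
\]
Let $s_i=\int\rho(W_1\cap\dots\cap W_i,W_0)$. By compactness, $s_i$ decreases to $s=\int\rho(A_1,W_0)$. The integral of $\log[A_n:A_0]$ is $ns$, and that of $\log[W_n:T]$ is $s_1+\dots+s_n$. As $A_n<W_n\cap M$, we obtain
\[
\int\rho(W_n\cap M,W_0)\ge\ell_n-o(n).
\]
Together with~\eqref{e:split} and~\eqref{e:second} this proves~\eqref{e:mean}. We may replace $W$ by $V$ in~\eqref{e:mean} while keeping $M$, since this changes the integrand by the coboundary of an integrable function.

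Let $Z_0$ be a countable dense subgroup of the centraliser of $a$ in $G$. Exhaust it by finite sets $E_1\subset E_2\subset\cdots$ and put $N(g)=\bigcap_kM_{E_k}(g)$. This is a decreasing intersection. By compactness the family $N$ is measurable and $\beta_{M_{E_k}}\to\beta_N$ pointwise. The integral formula follows by dominated convergence.

The family $N$ is $\Gamma$-equivariant. It is right $Z_0$-invariant, since $M_E(gz)=M_{zE}(g)$ for $z\in Z_0$. Let $u$ be an element with $a^{-n}ua^n\to1$; this convergence is exponential. For almost every $g$ we have $d(ga^n)=o(n)$. By Lemma~\ref{L:field}(1), for each $h$ we get $V_{gua^nh}=V_{ga^nh}$ for large $n$. Hence $N(gu)=N(g)$. Finally, the elements $p$ with $N(gp)=N(g)$ almost everywhere form a closed subgroup, which therefore contains $P$.
\end{proof}

\begin{corollary}\label{C:dense}
If $\Lambda$ is dense in $G_w$, then $\delta$ vanishes on the split tori of $G_w$.
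\end{corollary}

\begin{proof}
View $N$ as a function on $G_w$. For compact open subgroups $A,B$, the function $g\mapsto\beta_{N(g)}(A,B)$ is left invariant under $\phi^{-1}(A\cap B)$. This group is commensurable with $\Lambda$, hence dense in $G_w$. So the function is almost everywhere equal to a constant $c(A,B)$.

The constants are additive and $\Gamma$-invariant. Thus $\gamma\mapsto c(\gamma\cdot U,U)$ is a homomorphism $\Gamma\to\mathbb R$, and it vanishes. Hence $\beta_{N(g)}(V_{ga},V_g)=0$ almost everywhere.
\end{proof}

\begin{prop}\label{P:Kazhdan}
Suppose that $\Lambda$ is infinite, that $\bfG$ has $K_w$-rank at least two, and that $\delta$ vanishes on a maximal split torus of $G_w$. Then $\Lambda$ contains a $\{w\}$-arithmetic group.
\end{prop}

\begin{proof}
The Cartan decomposition and subadditivity give $\ell(h)=o(|h|)$ on $G_w$. Let $\Gamma$ act on $L^2(L)$ by conjugation, where $U$ has measure $1$, and let $\pi$ be the induced representation of $G$. For the unit vector $\xi(g)=1_{V_g}$, Jensen's inequality gives
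\[
\langle\pi(h)\xi,\xi\rangle=\int e^{-\rho(V_g,V_{gh})}\,dg\ge e^{-\ell(h)}.
\]
So $\langle\pi(\mu)^n\xi,\xi\rangle\ge e^{-o(n)}$ for every compactly supported probability measure $\mu$ on $G_w$. By property~(T), $\pi$ has a non-zero $G_w$-invariant vector. We may choose it invariant under a compact open subgroup of $G_{S-\{w\}}$ as well. One of its values is then a non-zero $f\in L^2(L)$ fixed by a $\{w\}$-arithmetic subgroup $\Sigma<\Gamma$.

The function $f*f^*$ is continuous, vanishes at infinity, is positive at the identity, and is $\Sigma$-invariant. So $L$ has a compact $\Sigma$-invariant identity neighbourhood $Q$. If $U_1\subset Q$ is a compact open subgroup, then $U_1(\sigma\cdot U_1)\subset Q^2$ for all $\sigma\in\Sigma$. Hence the indices $[\Lambda:\Lambda\cap\sigma\Lambda\sigma^{-1}]$ are bounded. By the theorem of Bergman and Lenstra~\cite{BL}, $\Sigma$ normalises a subgroup $\Lambda'<\Gamma$ commensurable with $\Lambda$.

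Take a non-central $\lambda\in\Lambda'$. The group $\Sigma\cap\lambda^{-1}\Sigma\lambda$ is Zariski dense, so it contains $\sigma$ with $[\lambda,\sigma]$ non-central. This commutator lies in the normal subgroup $\Lambda'\cap\Sigma$ of $\Sigma$, which therefore has finite index.
\end{proof}

\section{Around the Ramanujan conjecture}\label{S:Ramanujan}

In this section $\bfG=\mathbf{SL}_2$, the set $S$ is finite with $|S|\ge2$, and $\Lambda$ is an infinite commensurated subgroup of an $S$-arithmetic group $\Gamma$. Our goal is the following.

\begin{theorem}\label{T:SL2}
There is $w\in S$ such that $\Lambda$ is not discrete in $G_{S-\{w\}}$.
\end{theorem}

By Serre's solution of the congruence subgroup problem~\cite{Se}, we may pass to a finite index subgroup and assume that $\Gamma$ is a congruence subgroup. Then $L^2_0(X)$ is a tempered representation of each $G_v$. For the cuspidal spectrum this is the Ramanujan conjecture over function fields~\cite{Dr,La}. The continuous spectrum is unitarily induced, and the residual spectrum consists of the constants~\cite{Ha}.

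Let $q_v$ be the order of the residue field at $v$. Let $a_v\in G_v$ be a diagonal element of translation length $2$ on the Bruhat--Tits tree. Temperedness means in particular that the $C_v$-bi-invariant probability measure $\mu_{v,t}$ on $C_va_v^tC_v$ satisfies
\begin{equation}\label{e:tempered}
\|\mu_{v,t}\|_{L^2_0(X)}\le(2t+1)\,q_v^{-t}.
\end{equation}
Thus Section~\ref{S:drift} applies. We fix a dense tdlc representation, assume $\Lambda=\phi^{-1}(U)$, and put $\delta_v=\delta(a_v)$.

\begin{prop}\label{P:compare}
Let $v\neq w$ be places in $S$, and suppose that $\Lambda$ is unbounded at $v$. Then there is $\epsilon>0$ with
\[
\frac{\delta_v}{\log q_v}\le(1-\epsilon)\frac{\delta_w}{\log q_w}.
\]
\end{prop}

\begin{proof}
Let $N$ and $P$ be given by Proposition~\ref{P:contraction} for $a_v$. We construct a $\Lambda$-invariant function on $G_v$ and estimate its distribution from both sides.

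\emph{The function.} The formula $b(p)(g)=\beta_{N(g)}(V_{gp},V_g)$ defines a measurable, locally bounded cocycle $b\colon P\to L^2(X)$. Its mean $\chi$ is a continuous homomorphism $P\to\mathbb R$ with $\chi(a_v)=\delta_v$. It vanishes on compact subgroups and on the perfect group $G_{S-\{v\}}$.

We claim that $b-\chi$ is a coboundary. This is the usual spectral gap argument for commuting groups (compare~\cite{Sh}). Fix $\mu=\mu_{w,t}$ of norm less than $1$. As $1-\mu$ is invertible on $L^2_0(X)$, we can subtract a coboundary from $b-\chi$ so that the resulting cocycle $b'$ has $\int_{G_w}b'(h)\,d\mu(h)=0$. If $z\in P$ commutes with $G_w$, then
\[
b'(z)+zb'(h)=b'(h)+hb'(z)\qquad(h\in G_w).
\]
Integration gives $b'(z)=\mu b'(z)$, so $b'(z)=0$. Taking $z=a_v$, we see that $b'(h)$ is $a_v$-invariant, so it vanishes by the Howe--Moore property. This proves the claim.

Thus $b(p)(g)=\chi(p)+f(gp)-f(g)$ for some $f\in L^2(X)$. Define
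\begin{equation}\label{e:Phi}
\Phi(g)=f(g)+\beta_{N(g)}(U,V_g).
\end{equation}
For $\lambda\in\Lambda$ and $p\in P$ we have $\Phi(\lambda gp)=\Phi(g)-\chi(p)$ almost everywhere. So $\Phi$ is a function on $G_v$. Its restriction to $C_v$ descends to the boundary $C_v/(C_v\cap P)$ of the tree, which carries the $C_v$-invariant probability measure $\nu$.

\emph{The lower estimate.} Let $o$ be the vertex fixed by $C_v$, and let $\lambda\in\Lambda$ move $o$ by distance $2k>0$. Consider the ends $\xi$ whose ray from $o$ does not start towards $\lambda^{-1}o$. They form a set of measure at least $2/3$. The element $\lambda$ maps this set onto the shadow of $\lambda o$, multiplying $\nu$ by $q_v^{-2k}$. If $\kappa\in C_v$ represents such a $\xi$ and $\kappa'\in C_v$ represents $\lambda\xi$, then $\lambda\kappa\in\kappa'a_v^k(C_v\cap P)$. Hence
\[
\Phi(\lambda\xi)=\Phi(\xi)+k\delta_v .
\]
The group $\Lambda$ is unbounded and Zariski dense, so it contains a Schottky subgroup. Thus there is $\epsilon\in(0,1)$ such that, for infinitely many $k$, at least $q_v^{2\epsilon k}$ vertices of $\Lambda o$ are at distance $2k$ from $o$. Their shadows are disjoint. Choose $R$ with $\nu\{\Phi<-R\}\le1/3$. For these $k$,
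\begin{equation}\label{e:lower}
\nu\{\Phi\ge k\delta_v-R\}\ge\tfrac13\,q_v^{-2(1-\epsilon)k}.
\end{equation}

\emph{The upper estimate.} Fix $\eta>0$. We show that there is $R'$ such that, for all large $t$ and all $r$,
\begin{equation}\label{e:upper}
\nu\{\Phi\ge r\}\ge t^3q_w^{-2t}\quad\Longrightarrow\quad r\le(\delta_w+\eta)t+R'.
\end{equation}
Let $B=\{g\in C(0)\mid\Phi(g_v)\ge r\}$. Choose $g\in B$ and $\kappa\in C_w$ uniformly at random, and put $y=ga_w^t\kappa$. By~\eqref{e:Phi}, almost surely
\begin{equation}\label{e:move}
r\le\Phi(g)=\Phi(y)\le f(y)+\rho(U,V_y).
\end{equation}

We bound the last term first. By Kingman's theorem and mixing, there is $d_0$ such that for large $t$ the inequalities
\[
d(g'a_w^t)\le d_0,\qquad\rho(U,V_{g'a_w^t})\le(\delta_w+\eta)t
\]
hold for a proportion at least $9/10$ of all $g'\in C(0)$. If $g$ has the same $w$-coordinate as such a $g'$, then $y\in g'a_w^tC(0)$. Lemma~\ref{L:field}(2) then gives $\rho(U,V_y)\le(\delta_w+\eta)t+c(1+d_0)$. Membership in $B$ does not restrict the $w$-coordinate. So this bound holds with probability at least $9/10$.

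Next choose $R_0$ such that the indicator function $\psi$ of $\{f>R_0\}\subset X$ has mean at most $1/10$. The map $C(0)\to X$ has fibres of bounded size, so the push-forward of $1_B$ has $L^2$-norm $O(|B|^{1/2})$, where $|B|$ is the Haar measure. Since $B$ is right $C_w$-invariant, \eqref{e:tempered} shows that $f(y)>R_0$ with probability
\[
\frac1{|B|}\int_B\mu_{w,t}\psi\le\frac1{10}+O\bigl(t\,q_w^{-t}|B|^{-1/2}\bigr)=\frac1{10}+O(t^{-1/2}).
\]
For large $t$ both terms of~\eqref{e:move} are therefore under control with positive probability, and~\eqref{e:upper} follows.

By~\eqref{e:lower} we may apply~\eqref{e:upper} with
\[
r=k\delta_v-R,\qquad t=(1-\epsilon)\frac{\log q_v}{\log q_w}\,k+O(\log k).
\]
Divide by $k$, let $k\to\infty$, and then let $\eta\to0$.
\end{proof}

\begin{lemma}\label{L:commutator}
If $\delta_w=0$, then $\Lambda$ is not discrete in $G'=G_{S-\{w\}}$.
\end{lemma}

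\begin{proof}
By mixing and Markov's inequality, there is $d_0$ such that
\[
d(ga_w^n)\le d_0,\qquad\rho(U,V_{ga_w^n})=o(n)
\]
for all $g$ in a subset of $C(0)$ whose measure is bounded below independently of large $n$. Write $ga_w^n\in\gamma\Omega$. Then $\rho(U,\gamma\cdot U)=o(n)$, and $\gamma$ lies in a fixed compact subset of $G'$. The elements $g$ giving the same $\gamma$ form a set of measure $O(q_w^{-2n})$, so exponentially many $\gamma$ occur. Two of them are exponentially close in $G'$. Their quotient $\gamma_n\ne1$ satisfies, for some fixed $c_1>0$,
\[
\rho(U,\gamma_n\cdot U)=o(n),\qquad\|\gamma_n-1\|_v\le e^{-c_1n}\quad(v\in S-\{w\}).
\]
For large $n$ it is not central.

By Zariski density and the Noetherian property, there is a finite set $E\subset\Lambda$ with the following property: for all non-central $x,y\in\SL_2(\overline K)$, some $e\in E$ has $[x,eye^{-1}]\ne1$. The subgroup
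\[
\Lambda_n=\bigcap_{e\in E}e^{-1}(\Lambda\cap\gamma_n^{-1}\Lambda\gamma_n)e
\]
has index $e^{o(n)}$ in $\Lambda$. Fix a free subgroup of rank two in $\Lambda$. By the pigeonhole principle, $\Lambda_n$ contains a non-trivial word $\lambda_n$ of length $o(n)$ in its generators. For a suitable $e\in E$ the element $[\gamma_n,e\lambda_ne^{-1}]$ is non-trivial. It lies in $\Lambda$, and in $G'$ it is within $\exp(-c_1n+o(n))$ of the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:SL2}]
Since $\Lambda$ is infinite and discrete in $G$, it is unbounded at some $w\in S$. If it is bounded at all other places of $S$, it is not discrete in $G_{S-\{w\}}$. If it is also unbounded at $v\ne w$, apply Proposition~\ref{P:compare} to $(v,w)$ and to $(w,v)$. This gives $\delta_v=\delta_w=0$, and Lemma~\ref{L:commutator} applies.
\end{proof}

\section{Subgroups with a non-discrete projection}

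In this section we prove Theorem~\ref{T:nondiscrete}. Suppose first that $S$ is finite and that $\Lambda$ is not discrete in $G_w$. Then $|S|\ge2$. By property~(T), Section~\ref{S:drift} applies. By Lemma~\ref{L:Pink} the closure of $\Lambda$ in $G_w$ is either $G_w$ or compact open.

\subsection{Dense projection}\label{S:densecase}
If $\Lambda$ is dense in $G_w$, then Corollary~\ref{C:dense} and Proposition~\ref{P:Kazhdan} show that it contains a $\{w\}$-arithmetic group. By Lemma~\ref{L:adelic} it is $S'$-arithmetic, where $S'\subset S$ is the set of places at which it is unbounded.

\subsection{Compact open projection}
The study of the kernel $L_0$ below has a precedent in~\cite{FML}, where $\Lambda$ is assumed to be normal in a lattice.

Let $S'$ be the set of places at which $\Lambda$ is unbounded. It is non-empty and does not contain $w$. After intersecting $\Gamma$ and $\Lambda$ with $\bfG(\calO[S'\cup\{w\}])$, we may assume that $S=S'\cup\{w\}$.

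Take a dense tdlc representation of $(\Gamma,\Lambda)$, and let $L$ be the closure of the diagonal image of $\Gamma$ in its product with $G_w$. As $\Lambda$ is bounded at $w$, the map $\phi\colon\Gamma\to L$ is again a dense tdlc representation of $(\Gamma,\Lambda)$. The projection $\pi\colon L\to G_w$ has open and dense image, so it is onto. Let $L_0$ be its kernel.

\begin{lemma}\label{L:kernel}
The group $L_0$ is amenable.
\end{lemma}

\begin{proof}
The amenable radical of $L_0$ is normal in $L$. Dividing by it replaces $\Lambda$ with a larger commensurated subgroup, which is still bounded at $w$ and unbounded at all places of $S'$. So we may assume that the radical is trivial, and we have to show that $L_0=1$.

Since $\Lambda$ is bounded at $w$, Proposition~\ref{P:Kazhdan} shows that $\delta(a)>0$ for some $a$ in a split torus of $G_w$. Let $N$ be the corresponding family, viewed as a function on $G_w$.

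Fix $l\in L$ and choose $\gamma_k\in\Gamma$ with $\phi(\gamma_k)\to l$. Let $O\subset L$ be a compact open set. For large $k$ we have $\phi(\gamma_k)^{-1}O\phi(\gamma_k)=l^{-1}Ol$. So, for almost every $x\in G_w$, the group $N(\gamma_kx)$ meets $O$ if and only if $lN(x)l^{-1}$ does. Since $\gamma_k\to\pi(l)$ in $G_w$ and translation is continuous for local convergence in measure, we obtain
\[
N(\pi(l)x)=lN(x)l^{-1}\qquad\text{for almost every }x .
\]
Letting $l$ range over a countable dense subset of $L_0$, we see that $L_0$ normalises almost every $N(x)$. The closed amenable normal subgroup $N(x)\cap L_0$ of $L_0$ is then trivial. Hence $N(x)$ centralises $L_0$ and embeds in $G_w$.

If $\pi(N(x))$ were central for almost every $x$, the functions $\beta_{N(x)}$ would be uniformly bounded, and $\delta(a)$ would vanish. Therefore the centraliser $Z$ of $L_0$ in $L$ has non-central image in $G_w$. It is a closed normal subgroup, so $\pi(Z)=G_w$ and $L=ZL_0$. The centre of $L_0$ is amenable, hence trivial. Thus $L/Z\cong L_0$.

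Let $U<L$ be compact open. The commensurated subgroup $\Lambda^+=\phi^{-1}(UZ)$ has dense image in the open subgroup $UZ$, so it is dense in $G_w$. It is also unbounded at all places of $S'$. By Subsection~\ref{S:densecase} it has finite index in $\Gamma$. Hence $L_0\cong L/Z$ is compact, and so it is trivial.
\end{proof}

By the lemma, the open subgroup $L'=\pi^{-1}(C_w)$ is amenable. The group $\Gamma'=\Gamma\cap C_w$ is $S'$-arithmetic, so it has property~(T), and its image is dense in $L'$. Thus $L'$ is compact, and $\Lambda$ is commensurable with $\Gamma'$.

\subsection{Infinitely many places}
Let $S$ be infinite. By Lemma~\ref{L:Zariski} there is a finite $S_0\subset S$ such that $\Lambda_0=\Lambda\cap\bfG(\calO[S_0])$ is infinite. Pick $w\in S-S_0$. Then $\Lambda_0$ is commensurated in $\Gamma\cap\bfG(\calO[S_0\cup\{w\}])$. It is bounded at $w$, hence not discrete there. By the finite case it contains a $\{v\}$-arithmetic group for some $v\in S$. Lemma~\ref{L:adelic}, applied to $\Lambda$, finishes the proof of Theorem~\ref{T:nondiscrete}.\qed

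\section{Proof of Theorem~\ref{T:main}}

By Theorem~\ref{T:nondiscrete} we may assume that $S$ is finite. Let $\Lambda<\Gamma$ be infinite and commensurated. Proposition~\ref{P:A1} below provides a finite separable extension $F/K$ and a $K$-homomorphism
\[
\iota\colon R_{F/K}\mathbf{SL}_2\to\bfG
\]
with finite kernel, such that $\iota^{-1}(\Lambda)<\SL_2(F)$ is infinite. Let $S_F$ be the set of places of $F$ above $S$. Then $\iota^{-1}(\Gamma)$ is $S_F$-arithmetic, and it commensurates $\iota^{-1}(\Lambda)$.

By Theorem~\ref{T:SL2}, applied over $F$, there is $u\in S_F$ such that $\iota^{-1}(\Lambda)$ contains a sequence of distinct elements tending to the identity at all places of $S_F-\{u\}$. As $|S|\ge2$, some $w\in S$ does not lie below $u$. The image of the sequence tends to the identity in $G_w$. So $\Lambda$ is not discrete in $G_w$, and Theorem~\ref{T:nondiscrete} shows that it is $S'$-arithmetic for some non-empty $S'\subset S$.\qed

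\appendix

\section{Subgroups of type \texorpdfstring{$A_1$}{A1}}

Taking commutators with root elements is a classical device in the study of normal subgroups of arithmetic groups. We need it in a form that is valid for every type and characteristic.

\begin{prop}\label{P:A1}
Let $\bfG$ be $K$-isotropic, let $\Gamma$ be $S$-arithmetic with $S\neq\emptyset$, and let $\Lambda<\Gamma$ be infinite and commensurated. There are a finite separable extension $F/K$ and a $K$-homomorphism $\iota\colon R_{F/K}\mathbf{SL}_2\to\bfG$ with finite kernel, such that $\iota^{-1}(\Lambda)$ is infinite.
\end{prop}

We use the relative root theory of~\cite{BT}. Let $\varpi$ be the coroot of the highest relative root. Its weights on the Lie algebra lie in $\{0,\pm1,\pm2\}$. Let $M$ be its centraliser, and let $R^+$ be the unipotent radical of the parabolic subgroup it defines. Let $Z^\pm$ be the vector groups of weight $\pm2$. Then $Z^+$ is central in $R^+$. The relative reflection is represented by a $K$-point $s$ of $\langle Z^+,Z^-\rangle$, and it sends $\varpi$ to $-\varpi$.

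Work for the moment over $\overline K$, with root homomorphisms $x_\alpha$. In the reductive subgroup whose roots are those of even weight, $MZ^+$ is a parabolic subgroup with abelian unipotent radical. By~\cite{RRS}, $M$ has finitely many orbits on $Z^+$. Moreover, every double coset of $MZ^+$ in that subgroup is represented by a product of reflections in mutually orthogonal roots of $Z^+$, each long in its simple factor.

Let $\alpha_1,\dots,\alpha_r$ be such roots for the double coset of $s$. The product of their reflections sends $\varpi$ to $-\varpi$, so
\[
\varpi=\alpha_1^\vee+\dots+\alpha_r^\vee .
\]
The corresponding rank one subgroups commute with each other.

\begin{lemma}\label{L:generic}
Let $\Xi\subset\overline K$ be finite. There is a dense open $M$-invariant subset $\mathcal U\subset Z^+\times Z^-$, every point of which is $M$-conjugate to a pair
\[
\Bigl(\prod_ix_{\alpha_i}(1),\ \prod_ix_{-\alpha_i}(t_i)\Bigr)
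\]
with distinct $t_i\notin\Xi\cup\{0\}$.
\end{lemma}

\begin{proof}
Let $Z_0^\pm$ be the product of the root groups of the $\pm\alpha_i$. The coroots $\alpha_i^\vee$ rescale the coordinates of $Z_0^+$ independently. So it suffices to show that the conjugation map $M\times Z_0^+\times Z_0^-\to Z^+\times Z^-$ is dominant. We compute its differential at a pair as displayed.

Let $\alpha$ be a root of $Z^+$ other than the $\alpha_i$. The numbers $\langle\alpha,\alpha_i^\vee\rangle$ are non-negative, since $\alpha+\alpha_i$ is not a root. They are at most $1$, since $\alpha_i$ is long, and their sum is $2$. So exactly two of them equal $1$, say those for $i$ and $j$. Put $\alpha'=\alpha-\alpha_i-\alpha_j$. Then $\alpha\mapsto\alpha'$ is a bijection onto the roots of $Z^-$ other than the $-\alpha_k$.

Let $e_\alpha$ denote Chevalley basis vectors. The vectors $e_{\alpha-\alpha_j}$ and $e_{\alpha-\alpha_i}$ in the Lie algebra of $M$ are sent to
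\[
(\pm e_\alpha,\pm t_ie_{\alpha'})\qquad\text{and}\qquad(\pm e_\alpha,\pm t_je_{\alpha'}).
\]
The structure constants are $\pm1$ because the $\alpha_k$ are long. These two vectors are independent if $t_i\ne\pm t_j$. Hence the differential is surjective for generic $t_1,\dots,t_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:A1}]
Let $\Xi$ be the finite set of elements that are algebraic over the prime field and have degree at most $r$ over $K$. Let $\mathcal U$ be as in Lemma~\ref{L:generic}. Since $\Gamma\cap Z^+$ is Zariski dense in $Z^+$, it contains an element $e$ that lies both in the dense $M$-orbit and in the projection of $\mathcal U$.

By Lemma~\ref{L:Zariski} the group $\Lambda\cap e^{-1}\Lambda e$ is Zariski dense. So it contains an element $\lambda=umsu'$ of the open cell $R^+MsR^+$, with $K$-rational components, such that
\[
(e,e')\in\mathcal U,\qquad\text{where }e'=(ms)e(ms)^{-1}.
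\]
As $R^+$ centralises $e$, we have $[\lambda,e]=ue'e^{-1}u^{-1}$. This element lies in $\Lambda$.

The closures of the $\varpi$-orbits of $e$ and $e'$ are lines defined over $K$, so they generate a connected $K$-subgroup $\mathbf H$. Over $\overline K$ these lines are conjugate to
\[
\Bigl\{\prod_ix_{\alpha_i}(z)\Bigr\}_z\qquad\text{and}\qquad\Bigl\{\prod_ix_{-\alpha_i}(t_iz)\Bigr\}_z .
\]
They generate the whole product of the $r$ rank one subgroups. This follows from Goursat's lemma, because the $t_i$ are distinct and an automorphism of $\mathrm{PSL}_2(\overline K)$ that preserves both root groups and is trivial on one of them is trivial. The $K$-cocharacter $\varpi$ is non-trivial in every factor. Hence the simply connected cover of $u\mathbf Hu^{-1}$ is a product $\prod_jR_{F_j/K}\mathbf{SL}_2$, with separable extensions $F_j/K$ of degree at most $r$. Let $\iota$ be its map to $\bfG$.

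The unipotent elements $e$ and $ue'u^{-1}$ lift to $K$-points of the cover. Hence $[\lambda,e]$ lifts to an element $\kappa\in\iota^{-1}(\Lambda)$. Its component $\kappa_1\in\SL_2(F_1)$ has trace $2-t_i$ for some $i$. Since $t_i\notin\Xi$, the element $\kappa_1$ is semisimple of infinite order.

Choose $\sigma\in\iota^{-1}(\Gamma)\cap\SL_2(F_1)$ outside the torus containing $\kappa_1$. As $\iota^{-1}(\Lambda)$ is commensurated, it contains $[\kappa^k,\sigma]=[\kappa_1^k,\sigma]$ for all sufficiently divisible $k$. These elements of $\SL_2(F_1)$ are pairwise distinct. Take $F=F_1$ and restrict $\iota$ to the first factor.
\end{proof}

\end{document}
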